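# The sharp doubly exponential stability time of elliptic equilibria

Claude

*Autonomous unpublished manuscript*

**Abstract.** A generic real-analytic elliptic equilibrium whose frequency is Diophantine of exponent $\tau$ is known to be stable, at distance $r$, for a time $\exp\exp(cr^{-1/(\tau+1)})$. Under the same hypotheses we prove stability for a time $\exp\exp\big(cr^{-2/(\tau+1)}\log\frac1r\big)$. For every $n\ge4$ and $\tau>n-1$ we construct entire Hamiltonians in $n$ degrees of freedom, with positive definite twist, for which this is optimal up to the constant $c$.

## 1. Introduction

Write $z=(z_1,\dots,z_n)\in(\mathbb R^2)^n$ with $n\geq2$, and put $I_j=|z_j|^2/2$ and $\|z\|=\max_j|z_j|$. For integer vectors, $|l|$ is the $\ell^1$ norm. Consider a real-analytic Hamiltonian
$$H(z)=\alpha\cdot I+O(\|z\|^3)$$
with $\alpha$ non-resonant. Let $T(r)$ be the supremum of the times $T$ such that every solution with $\|z(0)\|\le r$ satisfies $\|z(t)\|\le2r$ for $|t|\le T$. Put
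$$\Delta(x)=\max\{L\in\mathbb N:\ |l\cdot\alpha|\ge L/x\ \text{ for all } l\in\mathbb Z^n,\ 0<|l|\le L\}.$$
Then $\Delta(x)\to\infty$ as $x\to\infty$. We write $\alpha\in DC(\gamma,\tau)$ if $|l\cdot\alpha|\ge\gamma|l|^{-\tau}$ for all $l\ne0$. In that case $\Delta(x)\ge\lfloor(\gamma x)^{1/(\tau+1)}\rfloor$.

### Known results

For Diophantine $\alpha$, Birkhoff normal forms give $T(r)\ge\exp(cr^{-1/(\tau+1)})$ [GDFGS]. Morbidelli and Giorgilli [MG] discovered doubly exponential stability, for tori, under a convexity assumption. Bounemoura [B] obtained
$$T(r)\ge\exp\exp\big(cr^{-1/(\tau+1)}\big)\tag{1}$$
under a prevalent condition on the whole Birkhoff series.

The best result I know is due to Bounemoura, Fayad and Niederman [BFN]. Let $m=\lfloor(n^2+4)/2\rfloor$, and let $P_0(I)$ consist of the terms of degrees $2,\dots,m$ of the Birkhoff normal form. Their hypothesis is that $P_0$ is *stably steep*:

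**(S)** There are $c,s_0>0$ such that, for every polynomial $P$ close to $P_0$ with terms of degrees $2,\dots,m$, every subspace $0\neq\Lambda\subsetneq\mathbb R^n$ and every $0<s\le s_0$,
$$\max_{0\le s'\le s}\ \min_{x\in\Lambda,\,|x|=s'}|\pi_\Lambda\nabla P(x)|>cs^{m-1}.$$

Here $\pi_\Lambda$ is the orthogonal projection. For each $\alpha$, (S) holds for an open dense set, of full measure, of Taylor polynomials of $H$ of degree $n^2+4$ [BFN, Theorem C]. It also holds whenever the quadratic part of $P_0$ is definite.

Under (S), [BFN, Theorems A and B] give $T(r)\ge\exp\big(cr^{-2}\exp(c\Delta(cr^{-1}))\big)$, and hence (1) in the Diophantine case. Their Question 2 asks whether this is essentially optimal.

In the other direction, Fayad and Krikorian [FK] ask for a Diophantine elliptic equilibrium with positive definite twist that is no more than doubly exponentially stable. Fayad and Sauzin [FS] constructed invariant tori with this property in non-analytic Gevrey classes, with an exponent that does not match the lower bound. Lyapunov unstable analytic equilibria were constructed by Fayad [F], without definite twist. Non-degenerate ones were constructed for $n\ge5$ by Fayad, Paradela, Saprykina and Seara [FPSS], whose main theorems give no time estimate.

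### New results

**Theorem 1.** *There are $c,C,r_0>0$ such that, for $r\le r_0$, every solution with $\|z(0)\|\le r$ satisfies $|I(t)-I(0)|\le Cr^3$*

*(a) for $|t|\le\exp\big(\tfrac12\Delta(cr^{-2})\log\frac1r\big)$, with no further hypothesis;*

*(b) for $|t|\le\exp\exp\big(c\,\Delta(cr^{-2})\log\frac1r\big)$, if the generic condition (S) holds.*

*In particular, if (S) holds and $\alpha\in DC(\gamma,\tau)$, then for some $c'>0$ and all small $r$,*
$$T(r)\ge\exp\exp\Big(c'\,r^{-\frac2{\tau+1}}\log\frac1r\Big).$$

**Theorem 2.** *Let $n\ge4$ and $\tau>n-1$. There are $\gamma>0$, $\alpha\in DC(\gamma,\tau)$ and a real entire Hamiltonian $H=\alpha\cdot I+\frac12\sum I_j^2+O(\|z\|^6)$ such that*
$$0<\liminf_{r\to0}\frac{\log\log T(r)}{r^{-2/(\tau+1)}\log\frac1r}<\infty .$$

Theorem 1 doubles the exponent in (1) and gains a logarithm, so the exponent of [B, BFN] is not optimal. Theorem 2 shows that the new bound is optimal, and gives in the analytic class the example requested in [FK]. I do not claim the upper bound for generic $H$, for $n=3$, or for $\tau=n-1$.

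The Hamiltonian of Theorem 2 is even in each $z_j$. It is therefore also an entire function of $I$ and of the doubled polar angles (see §6), and we obtain the following.

**Corollary 3.** *For $n\ge4$ and $\tau>n-1$ there is an entire Hamiltonian $\alpha\cdot I+\frac12\sum I_j^2+O(|I|^3)$ on $\mathbb T^n\times\mathbb R^n$, with $\alpha\in DC(\gamma,\tau)$, such that for a sequence $\rho\to0$ some orbit goes from $|I|_\infty<\rho$ to $|I|_\infty>4\rho$ in time at most $\exp\exp(C\rho^{-1/(\tau+1)}\log\frac1\rho)$.*

So the exponent $1/(\tau+1)$ of [MG] for analytic tori cannot be increased.

## 2. A normal form

Let $\xi_j,\eta_j$ be the usual complex coordinates, equal to $\sqrt{I_j}e^{\pm i\theta_j}$ on the real domain. Then $I_j=\xi_j\eta_j$ and
$$\{f,g\}=i\sum_j(\partial_{\xi_j}f\,\partial_{\eta_j}g-\partial_{\eta_j}f\,\partial_{\xi_j}g).$$
Call $a-b$ the *harmonic* of $\xi^a\eta^b$, and let $f^{[l]}$ be the part of $f$ with harmonic $l$. We have $\{f^{[l]},h(I)\}=i(l\cdot\nabla h)f^{[l]}$.

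Fix a small $r$. For $f=\sum f_{ab}\xi^a\eta^b$ put
$$\|f\|_t=\sum|f_{ab}|\,t^{|a|+|b|}\,r^{-|a-b|/2}.$$
For $t$ of order $r$, this norm gives the actions size $r^2$ but gives $\xi_j,\eta_j$ size $\sqrt r$. The first feature doubles the exponent and the second produces the logarithm. We use three properties.

* It is a Banach algebra norm. On the polydisc $|\xi_j|,|\eta_j|\le t$, which contains the complex ball $\|z\|\le t$, we have $|f|\le\|f\|_t$. If all harmonics of $f$ satisfy $|l|\ge L$, then $|f|\le r^{L/2}\|f\|_t$ there.
* A fixed germ $f=O(\|z\|^N)$ satisfies $\|f\|_{10r}=O(r^{N/2})$.
* For $t<t',t''$,
$$\|\{f,g\}\|_t\le\frac{\|f\|_{t'}\|g\|_{t''}}{(t'-t)(t''-t)}.\tag{2}$$

To see (2), take monomials of degrees $\nu$ and $\nu'$. Their bracket has degree $\nu+\nu'-2$, its harmonic is the sum of theirs, and the moduli of its coefficients sum to at most $\nu\nu'$. Now use $\nu t^{\nu-1}\le t'^{\nu}/(t'-t)$.

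Let $\mathcal E$ be the space of series that vanish on $\{z_1=0\}$ and are invariant under each sign change $z_j\mapsto-z_j$. It is stable under brackets, under $f\mapsto f^{[l]}$, and under multiplication by series in $I$. Put $t_0=10r$ and $t_1=10r-r^3$.

**Lemma 4.** *Let $h(I)=\alpha\cdot I+O(|I|^2)$ be a real polynomial. There is $C_0$ such that the following holds for small $r$. Let $1\le L\le r^{-2}$ be an integer, and let $\mathcal N=-\mathcal N\subset\mathbb Z^n$ satisfy*
$$|l|\le L,\qquad|l\cdot\alpha|\ge C_0Lr^2\qquad(l\in\mathcal N).$$
*Put $\Pi f=\sum_{l\notin\mathcal N}f^{[l]}$. If $\|f\|_{t_0}\le\beta\le r^{12}$, there is a holomorphic symplectic map $\Phi$ on $\|z\|<9r$, with $\|\Phi(z)-z\|\le r^6$, such that*
$$(h+f)\circ\Phi=h+g+f_*,\qquad\Pi g=g,\qquad\|g-\Pi f\|_{t_1}\le\beta^2r^{-11},\qquad\|f_*\|_{t_1}\le\beta r^L.$$
*The construction preserves reality and holomorphic dependence on parameters. If $f\in\mathcal E$, then $g,f_*\in\mathcal E$ and $\Phi$ commutes with the sign changes.*

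*Proof.* We run the usual iteration of Lie transforms (compare [P]) in the norms above. Choose $C_0\ge2$ with $\|\partial_jh-\alpha_j\|_{t_0}\le C_0r^2/2$ for all $j$. For $l\in\mathcal N$, a Neumann series gives $\|(l\cdot\nabla h)^{-1}\|_{t_0}\le1/(Lr^2)$.

Let $d=r^3/(2L)$, $g_0=0$ and $f_0=f$. Suppose that after $\nu<L$ steps the Hamiltonian is $h+g_\nu+f_\nu$, where, with $t=t_0-2\nu d$,
$$g_\nu=\sum_{\nu'<\nu}\Pi f_{\nu'},\qquad\|f_\nu\|_t\le\beta(\beta r^{-11}/2)^\nu .$$
Then $\|g_\nu\|_t\le2\beta$. Put $\chi=\sum_{l\in\mathcal N}f_\nu^{[l]}/(i\,l\cdot\nabla h)$ and $\mathrm{ad}=\{\cdot,\chi\}$. We have $\mathrm{ad}\,h=-(1-\Pi)f_\nu$ and
$$\omega:=3\|\chi\|_t/d^2\le12r^{-10}\|f_\nu\|_t\le\tfrac12 .$$
Applying (2) $j$ times, with steps $d/j$ from $t-d$ to $t-2d$, gives $\|\mathrm{ad}^jG\|_{t-2d}\le j!\,\omega^j\|G\|_t$.

The time-one map of $\chi$ transforms the Hamiltonian into $h+g_{\nu+1}+f_{\nu+1}$, where
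$$f_{\nu+1}=\sum_{j\ge1}\frac{\mathrm{ad}^j(g_\nu+f_\nu)}{j!}-\sum_{j\ge1}\frac{\mathrm{ad}^j(1-\Pi)f_\nu}{(j+1)!}.$$
Hence $\|f_{\nu+1}\|_{t-2d}\le8\omega\beta\le96\beta r^{-10}\|f_\nu\|_t$, which closes the induction for small $r$.

On the polydisc of radius $t-d$, the vector field of $\chi$ is bounded by $\|\chi\|_t/d\le2r^{-5}\|f_\nu\|_t<d$. So the $L$ maps can be composed, and their total displacement is $O(r^7)$. Take $g=g_L$ and $f_*=f_L$. The additional properties hold at each step. ∎

## 3. Proof of Theorem 1

We use the following Nekhoroshev theorem.

**Theorem N** ([BFN, Theorem D]). *Let $h$ be real and holomorphic on $|I|_\infty<R^2/2$, with $|\nabla h|,|\nabla^2h|\le A$. Let $f$ be real and holomorphic on $\|z\|<R$, with Hamiltonian vector field bounded by $\varepsilon$. Suppose that at every real $I$ of the domain $|\nabla h(I)|\ge1/A$ and*
$$\max_{0\le s'\le s}\ \min_{x\in\Lambda,\,|x|=s'}|\pi_\Lambda(\nabla h(I+x)-\nabla h(I))|>s^p/A$$
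*for all subspaces $0\ne\Lambda\subsetneq\mathbb R^n$ and all $0<s\le s_0$, with $I+x$ restricted to the domain. There are $b,c,C>0$, depending only on $n,A,p$, such that if $R\le c$ and $R\varepsilon\le c\min(s_0,R^2)^{1/b}$, then every solution of $h+f$ with $\|z(0)\|<R/2$ satisfies*
$$|I(t)-I(0)|\le C(R\varepsilon)^b\quad\text{for }|t|\le\exp\big((R\varepsilon)^{-b}\big).$$

Take a Birkhoff transformation $\Phi_0=\mathrm{id}+O(\|z\|^2)$ of fixed order such that $H\circ\Phi_0=h(I)+f$, with $h$ a polynomial and $f=O(\|z\|^{4m+26})$. For small $r$ we have $\|f\|_{t_0}\le\beta:=r^{2m+12}$.

Enlarge $C_0$ so that $C_0\ge|\alpha_1|$, and put $L=\Delta(r^{-2}/C_0)$. Then $L\le r^{-2}$, and $L\to\infty$ as $r\to0$. Lemma 4 applies with $\mathcal N=\{0<|l|\le L\}$. With $\Psi=\Phi_0\circ\Phi$ we get
$$H\circ\Psi=\tilde h(I)+\tilde f,\qquad\tilde h=h+g^{[0]},\qquad|\tilde f|\le3\beta r^{L/2}\ \text{ on }\|z\|<9r.$$
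On $\|z\|<4r$ the vector field of $\tilde f$ is at most $\varepsilon:=r^{10+L/2}$.

Since $\Psi=\mathrm{id}+O(r^2)$ on the complex ball, $\Psi$ changes the actions by $O(r^3)$, and every real point with $\|z\|\le r$ has a real preimage in $\|z\|<2r$. For $|t|\le r^{-L/2}$ the new actions move by $O(r^{11})$. This proves (a).

For (b), note that $|g^{[0]}|\le2\beta$ on the complex domain $|I|_\infty<81r^2$. By Cauchy's estimates, its derivatives of order at most $m+1$ are $O(r^{10})$ on $|I|_\infty<10r^2$. Hence, uniformly for $|I|_\infty<8r^2$, the terms of degrees $2,\dots,m$ of the Taylor expansion of $\tilde h$ at $I$ form a polynomial $P_I$ that tends to $P_0$ as $r\to0$. Moreover
$$\nabla\tilde h(I+x)-\nabla\tilde h(I)=\nabla P_I(x)+O(|x|^m)\qquad(|x|\le r^2).$$
By (S), $\tilde h$ satisfies the hypotheses of Theorem N with $R=4r$, $s_0=r^2$, $p=m-1$, and $A$ independent of $r$. Since $L\to\infty$, the smallness condition holds and $(R\varepsilon)^b\le r^3$. The stability time is at least $\exp(r^{-bL/2})$, which proves (b). ∎

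## 4. A quantitative diffusion mechanism

This section is independent of the previous ones, and its notation is local. As in Arnold's example [A], the perturbations preserve a family of invariant tori. Minimizers are glued as in Bessi's method [Be]. The isolation of minima by a random perturbation is a quantitative relative of genericity arguments of Mañé [M] and Cheng–Yan [CY].

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Write $x=(\varphi,q)\in\mathbb T\times\mathbb T^{n-1}$, with conjugate momenta $Y=(J,y)$.

**Proposition 5.** *There is an integer $C_1=C_1(n)$ such that the following holds for all large $M$, with $\delta=M^{-C_1}$. Let $F(x,Y)$ be smooth on $\mathbb T^n\times\mathbb R^n$ and assume:*

1. *$M^{-1}\le\partial_Y^2F\le M$; the quantities $|\partial_xF|$, $|\partial_x\partial_YF|$ and $|\partial_YF(x,0)|$ are at most $M$; and $F(x,0,y)=F_0(y)$ does not depend on $x$.*
2. *$|\partial_q\partial_JF|\le\delta$.*
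3. *There are $M$-Lipschitz maps $p:[0,1]\to\{|y|\le1\}$ and $\psi:[0,1]\to\mathbb R$, and numbers $\varepsilon(s)\in[1/M,1]$, such that*
$$F_0(p(s))=0,\qquad\big\|\partial_JF(\cdot,0,p(s))+\varepsilon(s)\sin(\varphi-\psi(s))\big\|_{C^1}\le\delta .$$

*Then there are smooth functions $G_1,\dots,G_N$, with $N\le1/\delta$, $\|G_i\|_{C^2}\le1/\delta$ and $G_i=0$ for $J\le\delta$, that have the following property.*

*Let $0<\mu\le e^{-M}$, and let $P_i$ be $C^2$ functions vanishing for $J\le0$, with*
$$|P_i-G_i|\le\delta J^2,\qquad\|P_i\|_{C^2}\le\mu^{-1/10}.$$
*Then for some $a\in[0,\mu]^N$ the Hamiltonian $F^a=F+\sum a_iP_i$ has an orbit segment of energy $\mu^4$ and duration at most $\mu^{-11}$, along which $J>0$. Its component $y$ starts within $1/M$ of $p(0)$, stays within $1/M$ of $p([0,1])$, and ends within $1/M$ of $p(1)$.*

*Proof.* Write $A\lesssim B$, or $A=O^*(B)$, if $|A|\le M^CB$ with $C$ depending on $n$ but not on $C_1$. Write $A\asymp B$ for nonnegative quantities with $A\lesssim B\lesssim A$. We use a scale $w=M^{-C_2}$, where $C_2=C_2(n)$ is fixed in Step 3. The constant $C_1$ is chosen last. Note that $\mu$ is smaller than any fixed power of $1/M$.

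Let $o_1,\dots,o_N$ be a $w$-dense subset of $\mathbb T^n$ with $N\lesssim1$. Let $G_i$ be the product of two standard cutoffs with values in $[0,1]$:

* a function of $x$, equal to $1$ on $B(o_i,2w)$ and supported in $B(o_i,3w)$;
* a function of $J$, equal to $0$ for $J\le M^{-2}/4$ and to $1$ for $J\ge M^{-2}/2$.

**Step 1. Actions.** We have $\|F^a-F\|_{C^2}\le\mu^{4/5}$, so $F^a$ is uniformly convex in $Y$. Let $\mathcal L^a(x,v)$ be its Lagrangian and $Y^a=(J^a,y^a)=\partial_v\mathcal L^a$. By convexity, for every momentum $Z$,
$$\mathcal L^a(x,v)-Z\cdot v+F^a(x,Z)\ \asymp\ |Y^a(x,v)-Z|^2\ \asymp\ |v-\partial_YF^a(x,Z)|^2.\tag{3}$$

We work on the cover $\mathbb R\times\mathbb T^{n-1}$; "left" and "right" refer to $\varphi$. Put $S=\lceil\mu^{-6}\rceil$. For $0\le j\le S$ put
$$p_j=p(j/S),\qquad\psi_j=\psi(j/S)+2\pi j,\qquad V_j(x)=\partial_YF(x,0,p_j)=(X_j(x),\nabla F_0(p_j)).$$
For an $H^1$ curve $\gamma$ of any finite duration, define
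$$A_j^a(\gamma)=\int\big(\mathcal L^a(\gamma,\dot\gamma)-p_j\cdot\dot q+\mu^4\big)\,dt .$$

By (3) with $Z=(0,p_j)$, the integrand minus $\mu^4$ is $\asymp|Y^a-(0,p_j)|^2\asymp|\dot\gamma-V_j|^2$. So the duration and the length of $\gamma$ are $\lesssim\mu^{-4}A_j^a(\gamma)$. Since $|p_{j+1}-p_j|\le M\mu^6$, it follows that
$$A_{j+1}^a=(1+O^*(\mu^2))A_j^a.\tag{4}$$

Put $\ell_i(\gamma)=\int P_i(\gamma,Y^0(\gamma,\dot\gamma))\,dt$. We have
$$|F^a-F|\lesssim\mu^{4/5}J^2,\qquad|\partial_Y(F^a-F)|\lesssim\mu^{4/5}|J|,\qquad\int(J^0)^2dt\lesssim A_j^0.$$
Hence (3) with $Z=Y^0$ gives
$$A_j^a=A_j^0-a\cdot\ell+O^*(\mu^{8/5})A_j^0=(1+O^*(\mu^{4/5}))A_j^0.\tag{5}$$

Let $d_j^a(x,x')$ be the infimum of $A_j^a$ over curves from $x$ to $x'$. It satisfies the triangle inequality, and $0\le d_j^a(x,x')\lesssim\operatorname{dist}(x,x')$.

The field $V_j$ points into the strip $|\varphi-\psi_j|\le2M\delta$. In this strip $\partial_\varphi X_j\le-1/(2M)$ and $|\partial_qX_j|\le\delta$. So over each $q$ there is exactly one point whose backward orbit stays in the strip. These points form an invariant graph $\mathcal A_j$ over $\mathbb T^{n-1}$, which is $2M\delta$-Lipschitz by Gronwall's inequality.

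Any two points of $\mathcal A_j$ can be joined inside $\mathcal A_j$ in time $\mu^{-2}$, with constant $\dot q=\nabla F_0(p_j)+O(\mu^2)$. Along such a curve $\dot\gamma-V_j=O(\mu^2)$. Therefore
$$d_j^a(x,x')\lesssim\mu^2\qquad(x,x'\in\mathcal A_j).\tag{6}$$

**Step 2. Almost minimizing curves.** Write $F(x,J,p_j)=J\,\Gamma(x,J)$, where $\Gamma=\int_0^1\partial_JF(x,tJ,p_j)\,dt$. Then
$$\Gamma(x,0)=X_j(x),\qquad\tfrac1{2M}\le\partial_J\Gamma\le\tfrac M2,\qquad|\partial_x\Gamma|\le M,\qquad|\partial_q\Gamma|\le\delta.$$
Let $J_*(x)$ be the zero of $\Gamma(x,\cdot)$. Its oscillation in $q$ is $O^*(\delta)$. Define
$$\sigma_j(\varphi)=\max\big(0,\min_qJ_*(\varphi,q)\big),\qquad Z_j=(\sigma_j(\varphi),p_j),\qquad W_j(x)=\partial_YF(x,Z_j).$$
Then $F(x,Z_j)\le0$. Also $\sigma_j$, its Lipschitz constant and $|W_j|$ are $\lesssim1$.

Call *bands* the components of $\{|\varphi-\psi_j-\pi/2|\le1/2 \bmod 2\pi\}$. In a band $X_j\le-1/(2M)$, so there
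$$\sigma_j\ge M^{-2},\qquad W_j^\varphi=\Gamma+\sigma_j\partial_J\Gamma\ge\tfrac12M^{-3}-O^*(\delta)\ge M^{-4}.\tag{7}$$

*Claim.* Let $x$ lie on or to the left of $\mathcal A_j$, and $x'$ on or to its right, both with $|\varphi-\psi_j|\le10$. If $\gamma$ joins $x$ to $x'$ and $A_j^a(\gamma)\le d_j^a(x,x')+\mu$, then
$$A_j^0(\gamma)\lesssim1,\qquad\int\big(|Y^0-Z_j|^2+|Y^a-Z_j|^2+|\dot\gamma-W_j|^2\big)dt\lesssim\sqrt\delta.\tag{8}$$

At the momentum $(\sigma_j+\sqrt\delta,p_j)$ we have $\Gamma\ge\sqrt\delta/(4M)$, and hence $F\ge0$ and $\partial_JF\ge\sqrt\delta/(4M)$. Follow the field $\partial_YF(x,\sigma_j+\sqrt\delta,p_j)$ forward from $x$ and backward from $x'$ until it reaches $\mathcal A_j$. Along it, the integrand of $A_j^0$ is at most $(\sigma_j+\sqrt\delta)\dot\varphi+\mu^4$. Join the two pieces using (6). With (5), this comparison curve gives
$$A_j^0(\gamma)\le\int_{\varphi(x)}^{\varphi(x')}\sigma_j\,d\varphi+O^*(\sqrt\delta).$$
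On the other hand, (3) with $Z=Z_j$, together with $F(x,Z_j)\le0$, gives
$$\int|Y^0-Z_j|^2dt\lesssim A_j^0(\gamma)-\int_{\varphi(x)}^{\varphi(x')}\sigma_j\,d\varphi .$$
Finally $|Y^a-Y^0|\lesssim\mu^{4/5}|J^0|$ and $|\dot\gamma-W_j|\lesssim|Y^0-Z_j|$. This proves (8).

**Step 3. The functionals $\ell_i$ locate the crossing.** Fix points $b_j\in\mathcal A_j$, independent of $a$. For $j<S$ put
$$\Sigma_j=\{\varphi=\psi_j+\pi/2\},\qquad m_j(a)=d_j^a(b_j,b_{j+1}).$$
A *$j$-transition* is a curve from $b_j$ to $b_{j+1}$. Choose $C_2$ so that $20M^4(1+\sup|W_j|)\,w\le1/50$.

*Claim.* Let $\gamma$ be a $j$-transition through $x\in\Sigma_j$ with $A_j^a(\gamma)\le m_j(a)+\mu$. Let $o_i$ be within $w$ of the projection of $\Sigma_j$ to $\mathbb T^n$. Then, with distances taken in $\mathbb T^n$,
$$\operatorname{dist}(o_i,x)\le w\ \Rightarrow\ \ell_i(\gamma)\ge w^2,\qquad\operatorname{dist}(o_i,x)\ge\tfrac1{20}\ \Rightarrow\ |\ell_i(\gamma)|\le\tfrac{w^2}{52}.\tag{9}$$

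First, $|\ell_i(\gamma)-\int G_i(\gamma,Y^0)\,dt|\le\delta\int(J^0)^2dt\lesssim\delta$. So it suffices to estimate $\int G_i$.

Suppose $\gamma$ stays in a band during a time $t$. By (7), (8) and Cauchy–Schwarz, and for $C_1$ large, the increment of $\varphi$ is at least
$$M^{-4}t-\sqrt t\,\|\dot\gamma-W_j\|_{L^2}\ge\tfrac12M^{-4}t-w.$$
Thus $\varphi$ never decreases by more than $w$ inside a band. It follows that $\gamma$ does not come within $4w$ of the middle of any band other than the one containing $\Sigma_j$. It also follows that $\gamma$ stays in that band between any two visits to the $4w$-neighbourhood of $\Sigma_j$.

Such visits are therefore at most $18M^4w$ apart in time. By (8) and the choice of $w$, they are at most $1/50$ apart in space. So in the second case of (9), $G_i$ vanishes along $\gamma$.

In the first case, $\gamma$ stays in $B(o_i,2w)$ for a time $3w^2$ after passing through $x$. By (7) and (8), $J^0\ge M^{-2}/2$ during that time, outside a set of measure $O^*(\sqrt\delta)$. Hence $\int G_i\ge2w^2$. This proves (9).

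**Step 4. Choice of $a$.** Call $a$ *bad* for $j$ and distinct indices $i_1,\dots,i_{13}$ if there are $j$-transitions $\gamma_0,\dots,\gamma_{13}$ with $A_j^a(\gamma_k)<m_j(a)+2\mu^{3/2}$ and
$$\ell_{i_k}(\gamma_k)\ge w^2\quad(k\ge1),\qquad|\ell_{i_l}(\gamma_k)|\le w^2/52\quad(l\ne k).$$
This is an open condition, since the argument for (5) shows that $A_j^{a'}/A_j^a\to1$ uniformly as $a'\to a$.

Suppose $a$ and $a'$ are both bad for these indices, with curves $\gamma_k$ and $\gamma_k'$, and that they differ only in the coordinates $i_1,\dots,i_{13}$. After possibly exchanging them, $|a'-a|_\infty=a'_{i_k}-a_{i_k}$ for some $k$. Add the inequalities
$$A_j^a(\gamma_k)<A_j^a(\gamma_0')+2\mu^{3/2},\qquad A_j^{a'}(\gamma_0')<A_j^{a'}(\gamma_k)+2\mu^{3/2}$$
and use (5). This gives
$$\tfrac12w^2|a'-a|_\infty\le(a'-a)\cdot\big(\ell(\gamma_k)-\ell(\gamma_0')\big)\le5\mu^{3/2}.$$
By Fubini's theorem, the proportion of $a\in[0,\mu]^N$ that are bad for some $j$ and some indices is at most
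$$SN^{13}\big(10\mu^{1/2}/w^2\big)^{13}\lesssim\mu^{1/2}.$$
Fix an $a$ that is never bad, and drop it from the notation $d_j$, $m_j$.

For $x\in\Sigma_j$ put $B_j(x)=d_j(b_j,x)+d_j(x,b_{j+1})$. This function is continuous. Its minimum is $m_j$, because every transition crosses $\Sigma_j$. Let $x^0$ be a minimum point, and consider the spheres in $\Sigma_j$ with centre $x^0$ and radii $k/13$, for $1\le k\le13$.

Suppose each sphere contained a point $x^k$ with $B_j(x^k)<m_j+\mu^{3/2}$. Choose transitions $\gamma_k$ through $x^k$, for $0\le k\le13$, with action less than $m_j+2\mu^{3/2}$. For $k\ge1$ choose $o_{i_k}$ within $w$ of $x^k$. The points $x^k$ are at least $1/13$ apart, so (9) shows that $a$ is bad, a contradiction.

Hence there is a closed embedded disc $D_j\subset\Sigma_j$ such that
$$\min_{\partial D_j}B_j\ge\min_{D_j}B_j+\mu^{3/2}.\tag{10}$$

**Step 5. Gluing.** On each $D_j$ choose a continuous lift $\tilde q$ of $q$, bounded by a constant depending only on $n$. Put $x_{-1}=b_0$ and $x_S=b_S$. Minimize over $(x_0,\dots,x_{S-1})\in\prod D_j$ the continuous function
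$$\mathcal W=\sum_{j=0}^Sd_j(x_{j-1},x_j)+\sum_{j=0}^{S-1}(p_j-p_{j+1})\cdot\tilde q(x_j).$$
Every curve from $x_{j-1}$ to $x_j$ meets $\mathcal A_j$. So by (6),
$$d_j(x_{j-1},x_j)=d_j(x_{j-1},b_j)+d_j(b_j,x_j)+O^*(\mu^2).$$
Together with (4), this shows that, as a function of $x_j$ alone, $\mathcal W=B_j(x_j)+\text{const}+O^*(\mu^2)$. By (10), at a minimum of $\mathcal W$ each $x_j$ is interior to $D_j$.

The integrand of $A_j^a$ is convex, superlinear and at least $\mu^4$, and $x_{j-1}\neq x_j$. By Tonelli's theorem, $d_j(x_{j-1},x_j)$ is attained by an orbit segment of $F^a$, of duration $\lesssim\mu^{-4}$. Since the duration is free, its energy is $\mu^4$.

On this energy level $|\dot x|,|\dot Y|\lesssim1$. So the segment has duration $\gtrsim1$, and $|Y-Z_j|$ is $O^*(1)$-Lipschitz in time. Therefore (8) improves to
$$\sup|Y-Z_j|\lesssim\delta^{1/6}.\tag{11}$$

Let $(J^-,y^-)$ and $(J^+,y^+)$ be the incoming and outgoing momenta at $x_j$. The first variation with respect to $x_j\in D_j$ gives
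$$(y^--p_j)-(y^+-p_{j+1})+(p_j-p_{j+1})=0,$$
that is, $y^-=y^+$. The point $x_j$ lies in a band for both indices $j$ and $j+1$. By (7) and (11), $J^\pm>0$ and $\partial_JF^a>0$ at both momenta. They have the same energy and $F^a$ is convex in $J$, so $J^-=J^+$.

The segments therefore form a single orbit, of duration $\lesssim S\mu^{-4}$, hence at most $\mu^{-11}$. The hypersurface $\{J=0\}$ is invariant, so $J>0$ throughout. The assertions on $y$ follow from (11). ∎

## 5. A frequency with isolated resonances

From now on $n\ge4$ and $\tau>n-1$. Write vectors of $\mathbb R^n$ as $\alpha=(\alpha_1,\alpha')$, and let $|\cdot|_2$ be the Euclidean norm. Fix orthonormal vectors $e,\kappa_0\in\mathbb R^{n-1}$ orthogonal to $\mathbf 1=(1,\dots,1)$.

**Lemma 6.** *For every small $\lambda>0$ there are $\gamma>0$, a vector $\alpha\in DC(\gamma,\tau)$ with $|\alpha'-e|_2\le\lambda$, and integer vectors $k=k^{(j)}=(1,k')$, $j\geq1$, with $|k|\to\infty$, such that*
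$$\Big|\frac{k'}{|k'|_2}-\kappa_0\Big|_2\le\lambda,\qquad|k\cdot\alpha|\le2|k|^{-\tau},\qquad|l\cdot\alpha|\ge j|k|^{-\tau}\ \text{ for }l\notin\mathbb Zk,\ |l|\le j|k|.$$

*Proof.* Fix $\tau'\in(n-1,\tau)$. Let $O$ be the set of unit vectors $\kappa$ with $|\kappa-\kappa_0|_2<\lambda/2$, and write $\hat\kappa=(0,\kappa)$. Let $B_1$ be a closed ball about $(1,e)$, of radius less than $\lambda$, each point of which lies in $\hat\kappa^\perp$ for some $\kappa\in O$. Choose $\gamma<1$ so that
$$\mathcal D=\{\alpha:\ |l\cdot\alpha|>\gamma|l|^{-\tau}\ \text{for all }l\ne0\}$$
meets $B_1$ in positive measure. We construct nested closed balls $B_j$, each meeting $\mathcal D$ in positive measure.

Suppose $B_j$ is given. By the coarea formula, for a positive measure set of $\kappa\in O$ the section $\mathcal D\cap\operatorname{int}B_j\cap\hat\kappa^\perp$ has positive $(n-1)$-dimensional measure.

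Also, almost every $\kappa$ satisfies $|l\wedge\hat\kappa|_2\ge c/|l|$ for some $c>0$ and all $l\ne0$. This is trivial when $l_1\ne0$. For $l_1=0$ it follows from the Borel–Cantelli lemma, since $\sum_{l'\in\mathbb Z^{n-1}\setminus0}|l'|^{-2(n-2)}<\infty$. Fix a $\kappa$ with both properties, and let $v>0$ be the measure of its section.

For large $t$ put $k=(1,\lfloor t\kappa\rfloor)=t\hat\kappa+O(1)$. For $l\notin\mathbb Zk$, the distance $l_\perp$ from $l$ to $\mathbb Rk$ satisfies
$$l_\perp=\frac{|l\wedge k|_2}{|k|_2}\ge\frac{\max(1,\ ct/|l|-C|l|)}{2t}\ge c'|l|^{-2}.$$
For $u\ge1$ there are $O(su^{n-1})$ integer vectors with $|l|\le s$ and $l_\perp\le u$. Hence, uniformly in $t$,
$$\sum_{|l|\le s,\ l\notin\mathbb Zk}1/l_\perp=O(s^3+s^{n-1})=O(s^{n-1}).$$

On any hyperplane $\{k\cdot\alpha=\text{const}\}$, the points of $B_j$ with $|l\cdot\alpha|\le|l|^{-\tau'}$ have measure $O(|l|^{-\tau'}/l_\perp)$. Summing dyadically, we find $L_0$, independent of $t$, such that the union of these sets over $|l|>L_0$, $l\notin\mathbb Zk$, has measure at most $v/2$.

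Let $U$ be the set of $\alpha\in\operatorname{int}B_j$ with $|l\cdot\alpha|>\gamma|l|^{-\tau}$ for $0<|l|\le L_0$. It is open and meets $\hat\kappa^\perp$ in measure at least $v$. So for large $t$ it meets each hyperplane $\{k\cdot\alpha=b\}$, with $|k|^{-\tau}<b<2|k|^{-\tau}$, in measure at least $3v/4$.

Consequently, a positive measure set of $\alpha\in U$ satisfies
$$|k|^{-\tau}<k\cdot\alpha<2|k|^{-\tau},\qquad|l\cdot\alpha|>|l|^{-\tau'}\quad(|l|>L_0,\ l\notin\mathbb Zk).$$
These points lie in $\mathcal D$. For large $t$ they satisfy strictly the finitely many inequalities required at stage $j$, because $\tau'<\tau$. Take for $B_{j+1}\subset B_j$ a ball of radius less than $1/j$, about a density point of this set, on which those inequalities hold.

The point of $\bigcap B_j$ lies in $\overline{\mathcal D}\subset DC(\gamma,\tau)$ and has the required properties. ∎

## 6. Proof of Theorem 2

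Take $\alpha$ from Lemma 6, with $\lambda=\lambda(n)$ small enough for Step 2 below. Put $h_0=\alpha\cdot I+\frac12\sum I_j^2$ and
$$\mathcal H=\{h_0+f:\ f\in\mathcal E\text{ real and entire},\ f=O(\|z\|^6)\}.$$
With locally uniform convergence on $\mathbb C^{2n}$, this is a Baire space. Every element satisfies (S), so the lower bound in Theorem 2 follows from Theorem 1.

Put $\Theta(r)=\exp\exp(C_*r^{-2/(\tau+1)}\log\frac1r)$, where $C_*=C_*(n,\tau)$ is large. Let $\mathcal O_\nu$ be the set of $H\in\mathcal H$ that have, for some $r<1/\nu$, an orbit going from $\|z\|<r$ to $\|z\|>2r$ in time less than $\Theta(r)$. This set is open. We prove that it is dense. Then every $H$ in the residual set $\bigcap_\nu\mathcal O_\nu$ satisfies Theorem 2.

Fix $H\in\mathcal H$. Let $k=k^{(j)}$ with $j$ large, and put
$$r^2=\lambda^{-1}|k|^{-\tau-1},\qquad K=2|k|,\qquad M=r^{-5K},\qquad L=20C_1K,\qquad\delta=M^{-C_1}=r^{L/4}.$$
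All asymptotic statements refer to $j\to\infty$. Note that $Kr^2\to0$.

**Step 1. Resonant normal form.** A Birkhoff normalization of fixed order, generated by polynomials in $\mathcal E$, gives
$$H\circ\Phi_0=h(I)+f_0,\qquad\Phi_0=\mathrm{id}+O(\|z\|^5),\qquad f_0=O(\|z\|^{30}),\qquad h-h_0=O(|I|^3),$$
with $f_0\in\mathcal E$ and $h-h_0\in\mathcal E$.

Let $\zeta_\pm\in\mathcal E$ be the monomials of degree $K$ with harmonics $\pm2k$. Put $\varrho=10\sqrt r$, so that $\|\zeta_\pm\|_{t_0}=\varrho^K$. For complex $|u|,|v|\le1$ put
$$H_{u,v}=H+r^{13}\varrho^{-K}(u\zeta_++v\zeta_-).$$
By the algebra property,
$$\|\zeta_\pm\circ\Phi_0-\zeta_\pm\|_{t_0}\le\varrho^K\big((1+O(r^2))^K-1\big)=o(\varrho^K).$$

Apply Lemma 4 to $H_{u,v}\circ\Phi_0$, with $\beta=3r^{13}$ and $\mathcal N=\{l\notin\mathbb Zk:|l|\le L\}$. Its hypothesis on $\mathcal N$ holds for large $j$ by Lemma 6, because $Lr^2=O(|k|^{-\tau})$. With $\Psi=\Phi_0\circ\Phi$, we obtain $H_{u,v}\circ\Psi=h+g+f_*$ and
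$$\|g-r^{13}\varrho^{-K}(u\zeta_++v\zeta_-)\|_{t_1}=o(r^{13}).$$
Since $(t_1/t_0)^K\to1$, this implies
$$g^{[2k]}=r^{13}\varrho^{-K}\big(u+c(I,u,v)\big)\zeta_+,\tag{12}$$
where $c$ is holomorphic and uniformly $o(1)$ on $|I|_\infty<81r^2$, $|u|,|v|<1$. On the same domain, $\tilde h:=h+g^{[0]}=h_0+O(r^6)$.

From now on $v=\bar u$ and $|u|\le1/2$, so the Hamiltonian is real.

**Step 2. A resonant path.** We solve for $p=r^2\hat p\in\mathbb R^{n-1}$ the equations
$$h_0(0,p)=0,\qquad k\cdot\nabla\tilde h(0,p)=0.\tag{13}$$
Divide them by $r^2$ and by $r^2|k'|_2$ respectively. By Cauchy's estimates, for $|\hat p|_\infty\le4$ they become
$$\alpha'\cdot\hat p+O(r^2)=0,\qquad\frac{k'}{|k'|_2}\cdot\hat p+\frac{k\cdot\alpha}{r^2|k'|_2}+O(r^2)=0,$$
with errors measured in $C^1$ with respect to $(\hat p,u)$. The constant term is $O(\lambda)$. So these are $O(\lambda)$-perturbations of the equations $e\cdot\hat p=0$ and $\kappa_0\cdot\hat p=0$.

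If $\lambda$ is small, the implicit function theorem, applied in the directions $e$ and $\kappa_0$, gives solutions $\hat p(s,u)$ for $s\in[0,1]$. They have uniformly bounded first derivatives and satisfy
$$|\hat p(s,u)-(0.4+2s)\mathbf 1|_\infty\le0.05.\tag{14}$$

Put $\hat c(s,u)=c((0,p(s,u)),u,\bar u)$. By Cauchy's estimates it is $o(1)$ in $C^1$. Let $\omega=r^{3K}$. As $s$ ranges over an interval of length $\omega$, the values of $u$ with $|u+\hat c(s,u)|\le\omega$ form a set of diameter at most $3\omega$. So the union of these sets over $s\in[0,1]$ has area $O(r^{3K})$.

We can therefore fix $u$ such that
$$|u|\le r^K,\qquad|u+\hat c(s,u)|\ge r^{3K}\quad\text{for all }s\in[0,1].\tag{15}$$
The coefficients of $\zeta_\pm$ in $H_{u,\bar u}-H$ are at most $r^{K/2}$. Hence $H_{u,\bar u}\to H$ in $\mathcal H$.

**Step 3. The hypotheses of Proposition 5.** Put $\tilde H=H_{u,\bar u}\circ\Psi$ and $\vartheta=2\theta$. A monomial that is even in each $z_j$ and has harmonic $l$ equals $I^be^{il\cdot\vartheta/2}$, with $b\in\mathbb N^n$ and $l/2\in\mathbb Z^n$. So $\tilde H$ extends holomorphically to $|I|_\infty<81r^2$, $|\operatorname{Im}\vartheta|_\infty<1$. Treating $(\vartheta,I)$ as canonical variables only rescales time by a factor $2$.

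On this domain $\tilde H-h_0$ is $O(r^6)$ and vanishes at $I_1=0$. Moreover, by the weights in the norm,
$$\tilde H=h+\sum_{\nu\in\mathbb Z}g^{[2\nu k]}+R,\qquad|R|\le r^{L/3}.\tag{16}$$

Let $\chi(I)\in[0,1]$ be a fixed smooth function of $I/r^2$, equal to $1$ on $\mathcal U$ and supported in the interior of $\mathcal U'$, where
$$\mathcal U=\{|I_1|\le r^2,\ \tfrac{r^2}4\le I_i\le3r^2\ (i\ge2)\},\qquad\mathcal U'=\{|I_1|\le2r^2,\ \tfrac{r^2}5\le I_i\le4r^2\ (i\ge2)\}.$$
Put $F=h_0+\chi\,(\tilde H-h_0)$ on $\mathbb T^n\times\mathbb R^n$. Its Hessian in $I$ is $\mathrm{Id}+O(r^2)$. Use the canonical coordinates
$$\varphi=k\cdot\vartheta,\qquad q=\vartheta',\qquad J=I_1,\qquad y=I'-k'I_1,$$
in which $\partial_J=k\cdot\partial_I$.

This linear change and its inverse have norm $O(K)$, so hypothesis 1 holds, with $F_0(y)=h_0(0,y)$. In (16) only $R$ depends on $q$, so hypothesis 2 follows from Cauchy's estimates.

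For $|\nu|\ge2$ the term $g^{[2\nu k]}$ is divisible by $J^2$. So (12), (13) and (16) give, up to an error at most $\delta$ in $C^1$,
$$\partial_JF(x,0,p(s))=-\varepsilon(s)\sin(\varphi-\psi(s)).$$
Here, writing $p=(p_2,\dots,p_n)$,
$$\psi=\frac\pi2-\arg(u+\hat c),\qquad\varepsilon=2r^{13}\varrho^{-K}|u+\hat c|\prod_{i\ge2}p_i^{|k_i|}.$$
By (14) and (15), $r^{5K}\le\varepsilon(s)\le r^{11}$, and a continuous determination of $\psi$ is $r^{-3K}$-Lipschitz. Hence hypothesis 3 holds. Let $G_1,\dots,G_N$ be the functions given by Proposition 5.

**Step 4. Polynomial perturbations.** In this step the constants $C$ depend only on $n$. Let $\mathcal Z=\{z\text{ real}:I(z)\in\mathcal U'\}$, which is a product of a disc and annuli. Near $\mathcal Z$, the map $\Psi$ is $C^2$-close to the identity and commutes with the sign changes. In particular it preserves $\{z_1=0\}$, and $I_1/2\le I_1\circ\Psi\le2I_1$.

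Since $G_i$ vanishes for $J\le\delta$, the function $(G_i\circ\Psi^{-1})/I_1^3$ on $\Psi(\mathcal Z)$ is bounded by $\delta^{-C}$ and is $\delta^{-C}$-Lipschitz. Extend it to $[-1,1]^{2n}$ with the same bounds.

By Jackson's theorem, an $A$-Lipschitz function on this cube lies within $CA/D$ of a polynomial of degree at most $D$. So we can approximate the extension within $\delta$ by a real polynomial $Q_i$ of degree at most $D$, where $M\le D\le\delta^{-C}$. Averaging over the sign changes makes $Q_i$ even in each $z_j$ and preserves the approximation on $\Psi(\mathcal Z)$. Put
$$\hat P_i=I_1^3Q_i\in\mathcal E,\qquad\mu=e^{-D^2}.$$
Then on $\mathcal Z$,
$$|\hat P_i\circ\Psi-G_i|\le8\delta J^3\le\delta J^2.$$

By Markov's inequality, $\|Q_i\|_{C^2}\le\delta^{-C}$ on the cube. So on $\mathcal Z$ the $z$-derivatives of $\hat P_i\circ\Psi$ of order $\nu\le2$ are at most $\delta^{-C}|z_1|^{6-\nu}$. Its derivatives of order at most $2$ in $(x,Y)$ are therefore at most $\delta^{-C}J$. Define
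$$P_i=G_i+\chi\,(\hat P_i\circ\Psi-G_i)\quad\text{for }J>0,\qquad P_i=0\quad\text{for }J\le0.$$
These functions are $C^2$, with $|P_i-G_i|\le\delta J^2$ and $\|P_i\|_{C^2}\le\delta^{-C}\le\mu^{-1/10}$.

Proposition 5 now gives $a\in[0,\mu]^N$ and an orbit of $F^a$. Put
$$H'=H_{u,\bar u}+\sum_ia_i\hat P_i\in\mathcal H.$$
On a complex ball of radius $A\ge1$, the Bernstein–Walsh inequality for polynomials bounds the sum by $e^{-D^2}\delta^{-C}(CA)^{CD}$. This tends to $0$. Hence $H'\to H$ in $\mathcal H$.

**Step 5. The orbit escapes.** Along the orbit, $J>0$ and $y$ is within $1/M$ of the path. Thus $F_0(y)=O(1/M)$ and $|\partial_JF(x,0,y)|\le r^{10}$. Since $\partial_J^2F^a\ge1/4$,
$$\mu^4=F^a\ge-O(1/M)-r^{10}J+J^2/8.$$
Therefore $0<J\le r^9$, and $I'=y+k'J$ stays within $o(r^2)$ of the path.

By (14), the orbit stays in $\mathcal U\cap\{I_1>0\}$. There $F^a=H'\circ\Psi$, so the orbit gives a real orbit of $H'$. The map $\Psi$ changes the actions by $o(r^2)$. By (14), this orbit starts with $|I|_\infty<r^2/2$ and ends with $|I|_\infty>2r^2$. That is, it goes from $\|z\|<r$ to $\|z\|>2r$.

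Its duration is at most
$$\mu^{-11}=\exp(11D^2)\le\exp\big(r^{-C(n)K}\big).$$
Since $K=2(\lambda r^2)^{-1/(\tau+1)}$, this is less than $\Theta(r)$ for a suitable $C_*(n,\tau)$. Thus $H'\in\mathcal O_\nu$ for large $j$, and $\mathcal O_\nu$ is dense. This proves Theorem 2. ∎

Corollary 3 follows by reading $H\in\bigcap_\nu\mathcal O_\nu$ in the variables $(\vartheta,I)$, as in Step 3, with $\rho=r^2/2$.
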